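\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,fullpage,hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator*{\Res}{Res}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
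\newtheorem{example}[theorem]{Example}

\title{Witten's $r$-spin numbers as Euler numbers and their continuation to negative spin}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14H10, 14N35; Secondary 14C17, 52B20}
\keywords{Witten $r$-spin class, Theta class, cosection localisation, piecewise polynomiality}

\begin{document}

\begin{abstract}
In 1992 Witten treated the $r$-spin intersection numbers as Euler numbers of a vector bundle, and proposed to continue them to negative $r$. The bundle in question is not locally free, and the numbers were later defined by a virtual class. We show that both parts of the original picture hold, in every genus and for any number of points. First, every $r$-spin descendant integral is, up to an explicit factor, the Euler number of a vector bundle on a canonical blow-up of the moduli space of spin curves. There are no correction terms, and the Witten map plays no role in the construction. Second, these Euler numbers are piecewise polynomial, and the same polynomials evaluated at negative $r$ give the descendant integrals of the Theta classes. At $r=-1$ every one of the polynomials yields the Euler characteristic of $\mathcal{M}_{g,n}$. One of them also yields the amplitudes of the $c=1$ string with a single negative momentum, as conjectured by Mukhi and Vafa.
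\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An $r$-spin structure on a pointed curve $(C,p_1,\dots,p_n)$ is a line bundle $L$ with an isomorphism
\begin{equation}\label{eq:root}
L^{\otimes r}\cong\omega_{\log}\Bigl(-\sum_{i=1}^n k_ip_i\Bigr),
\qquad \omega_{\log}=\omega_C\Bigl(\sum_{i=1}^n p_i\Bigr).
\end{equation}
For $r\ge2$ one would like to integrate the Euler class of the spaces $H^1(C,L)$ over the moduli of such structures. In positive genus the dimension of these spaces jumps. Witten \cite{Wit93} corrected for the jumps using the non-linear map $u\mapsto u^{r-1}$ from $H^0(C,L)$ to $H^1(C,L)^\vee$. The resulting virtual class $W^r_{g,n}$ was constructed algebraically in \cite{PV01,CLL15}, and its descendant integrals solve the $r$-KdV hierarchy \cite{FSZ10}.

For $r\le-2$ and $k_i<0$, the bundle $L$ never has sections, so the spaces $H^1(C,L)$ do form a vector bundle. Its Euler class gives the Theta class, introduced by Norbury \cite{Nor23} for $r=-2$ and by Chidambaram, Garcia-Failde and Giacchetto \cite{CGG22} in general.

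In Witten's work on gauged WZW models \cite{Wit92}, positive and negative $r$ belong to a single theory. Its correlators are written as Euler numbers and are continued in the level $r-2$, down to the value $r=-1$, where the Euler characteristic of the moduli space of curves appears. Mukhi and Vafa \cite{MV93} conjectured that the correlators at $r=-1$ are the amplitudes of the $c=1$ string at the self-dual radius. This picture raises two mathematical questions. Are the $r$-spin numbers really Euler numbers of vector bundles? And can they be continued in $r$ so as to give the geometrically defined numbers at negative $r$? We give a precise form to both questions and answer them affirmatively.

Fix $g\ge0$ and $n\ge1$, and set
\[
b=2g-2+n>0,\qquad N=3g-3+n .
\]
For a vector $q$ we write $|q|=\sum_iq_i$ and $q_I=\sum_{i\in I}q_i$. We call $(r,k)\in\Z\times\Z^n$ \emph{admissible} if $|r|\ge2$, if $|k|=(r+1)b$, and if each ratio $k_i/r$ is positive and not an integer. Then $\deg L=-b$. Over smooth curves, the spaces $H^1(C,L)$ therefore form a vector bundle whose rank is the dimension $N$ of the moduli space. The sheaf $R^1\pi_*L$ becomes locally free modulo torsion on a canonical blow-up. We denote by $\sE_{g,n}(r;k)$ the Euler number of the resulting bundle, divided by the degree $|r|^{2g-1}$ of the map to $\Mb_{g,n}$ (definition~\ref{def:E}). For $r<0$ no blow-up is needed, and one gets the descendant integrals of the Theta class.

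\begin{introthm}[Theorem~\ref{thm:euler}]\label{thm:A}
Let $r\ge2$, and let $k_i=rd_i+a_i+1$ with $d_i\ge0$ and $0\le a_i\le r-2$. The integrand below has degree $N$ exactly when $(r,k)$ is admissible, and in that case
\[
\sE_{g,n}(r;k)=\frac{(-1)^{N-|d|}}{r^{g}}\,
\prod_{i=1}^n\Bigl(\frac{a_i+1}{r}\Bigr)_{d_i}
\int_{\Mb_{g,n}}W^r_{g,n}(a_1,\dots,a_n)\,\psi_1^{d_1}\cdots\psi_n^{d_n},
\]
where $(x)_d=x(x+1)\cdots(x+d-1)$.
\end{introthm}

Thus all $r$-spin descendant integrals are determined by the sheaves $R^1\pi_*L$ alone.

To describe the dependence on $r$, put $q=k/r$. This vector lies in $\R^n_{>0}$ for both signs of $r$, and it determines $r$ through $|q|=b(1+1/r)$. The hyperplanes
\begin{equation}\label{eq:walls}
b\,q_I=j\,|q|,\qquad \varnothing\ne I\subsetneq\{1,\dots,n\},\quad j=1,\dots,b-1,
\end{equation}
cut $\R^n_{>0}$ into finitely many open cones, which we call \emph{chambers}.

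\begin{introthm}[Theorem~\ref{thm:poly}]\label{thm:B}
For each chamber $\mathfrak c$ there is a polynomial $P_{\mathfrak c}$ of degree at most $4g-3+n$ such that
\[
\sE_{g,n}(r;k)=P_{\mathfrak c}(k/r)
\]
for every admissible $(r,k)$ with $k/r\in\overline{\mathfrak c}$, whether $r$ is positive or negative. The values with either sign of $r$ determine $P_{\mathfrak c}$.
\end{introthm}

The descendant integrals of the Witten classes and of the Theta classes are therefore polynomial continuations of each other. The remaining negative value $r=-1$ corresponds to the hyperplane $|q|=0$. Write $\cS(z)=\sinh(z/2)/(z/2)$.

\begin{introthm}[Propositions~\ref{prop:amplitude} and~\ref{prop:chi}]\label{thm:C}
The polynomials behave as follows at $r=-1$.
\begin{enumerate}
\item For every chamber, $P_{\mathfrak c}(0)$ is the orbifold Euler characteristic $\chi(\mathcal{M}_{g,n})$.
\item Let $n\ge2$ and let $\mathfrak c_0$ be the chamber $q_1+\dots+q_{n-1}<|q|/b$. If $\kappa=k_1+\dots+k_{n-1}$, then
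\[
P_{\mathfrak c_0}(-k_1,\dots,-k_{n-1},\kappa)
=\prod_{j=1}^{b-1}(\kappa-j)\cdot[z^{2g}]\,
\frac{\cS(k_1z)\cdots\cS(k_{n-1}z)}{\cS(z)^{\kappa+2}} .
\]
\end{enumerate}
\end{introthm}

Up to normalisation, the right-hand side in (2) is the genus $g$ amplitude of the $c=1$ string with momenta $(k_1,\dots,k_{n-1},-\kappa)$, $k_i>0$. This confirms the prediction of Mukhi and Vafa in all genera for these momenta. We make no claim about the other kinematic regions.

\subsection*{Method of proof}

The Witten class is a sum of contributions from the components of a normal cone. The part of the cone lying over smooth curves contributes the Euler number, so we have to show that every other component contributes zero. A general point of such a component is the limit of a torsion class in $H^1$ along a smoothing of a nodal curve. A concavity argument at the nodes produces a component $C_v$ of that curve on which the limit satisfies more conditions than $C_v$ has moduli. The contribution then factors through a Thom class that vanishes for dimension reasons. This argument uses no integrability.

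Theorem~\ref{thm:B} combines theorem~\ref{thm:A} with the known topological recursion for the Witten and Theta classes, so it does not give a new proof of those results. We expand the closed formula for the correlators as a sum over integer flows on graphs. A change in the sign of $r$ reverses all the flows, and Ehrhart--Macdonald reciprocity shows that the polynomials are unchanged. The continuation holds for the integrals only, and fails for the cohomology classes (remark~\ref{rem:classes}).

\subsection*{Relation to earlier work}

Several of the ingredients, and some special cases, are known.
\begin{itemize}
\item Br\'ezin and Hikami \cite{BH12} computed $r$-spin numbers with few marked points as functions of $r$ and continued them to negative values. The one-point case of theorem~\ref{thm:C}(1) is due to them and to Liu, Vakil and Xu \cite{LVX17}. Mukhi and Vafa \cite{MV93} tested their conjecture in genus $0$ and on the partition function. Pandharipande, Pixton and Zvonkine \cite{PPZ19} proved that $r^{g-1}W^r_{g,n}(a)$ is polynomial in large $r$ when $a$ is fixed and $|a|=2g-2$.

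\item The numbers $\sE_{g,n}$ are instances of the Euler classes of Hu and Li \cite{HL11}; see also \cite{CMMP23}. In Gromov--Witten theory these define reduced invariants. Their comparison with the virtual invariants was carried out in genus one \cite{LZ09,CL15} and, for quasimaps, in genus two \cite{LLO}, and it involves correction terms. We take from Chang and Li \cite{CL15} the strategy of treating the normal cone one component at a time. To our knowledge, the comparison for the Witten class is new.

\item Absorbing $\psi$-classes into the twists $k_i$ is the descent property of \cite{JKV01,PV01}. Our dimension argument resembles the one behind the boundary conditions of open intersection theory \cite{PST}.

\item The closed formula used in section~\ref{sec:continuation} comes from \cite{ABDKS22,Hoc23,ABDKS24,BCGS25}, and it has the same shape for both signs of $r$. What we add is the chamber structure and the equality of the polynomials. Counting flows is the method of \cite{CJM11,AB17} for proving piecewise polynomiality. Similar counts underlie the leaky Hurwitz numbers of \cite{CMR22,HK26}.
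\end{itemize}

\section{Spin curves, Euler numbers and the Witten class}

We work over $\C$. Chow groups and cohomology have rational coefficients.

\subsection{Spin curves}

Let $M$ be the stack of stable twisted curves of genus $g$ with $n$ ordinary marked points, equipped with a line bundle $L$ as in \eqref{eq:root}. The stabiliser of a node is cyclic and acts faithfully on $L$. The stack $M$ is smooth and proper of dimension $N$, and the locus $M^\circ$ of smooth curves is dense \cite{AJ03}. The map $p\colon M\to\Mb_{g,n}$ has degree $|r|^{2g-1}$. We denote the universal curve by $\pi$.

Let $(r,k)$ be admissible. Write
\[
k_i/r=d_i+\theta_i,\qquad d_i\in\Z_{\ge0},\quad 0<\theta_i<1,
\]
and set $L_0=L(\sum_id_ip_i)$ and $J=\pi_*(L_0/L)$. Since $c_1(L_0|_{p_i})=\theta_i\psi_i$, filtering by the order of vanishing gives
\begin{equation}\label{eq:J}
c_{\mathrm{top}}(J)=\prod_{i=1}^n(\theta_i)_{d_i}\,\psi_i^{d_i}.
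\end{equation}

We need compatible resolutions of $R\pi_*L$ and $R\pi_*L_0$. Let $\mathcal H$ be a high power of $\omega_{\log}$. Then $L_0$ is a subbundle of $\mathcal A=L_0\otimes\mathcal H\otimes\pi^*(\pi_*\mathcal H)^\vee$. The sheaves $\mathcal A$, $\mathcal A/L$ and $\mathcal A/L_0$ are flat over $M$ and have no $H^1$ on the fibres. Their push-forwards $A$, $B$ and $B_0$ are vector bundles, and
\begin{equation}\label{eq:resolution}
R\pi_*L=[A\xrightarrow{\ \partial\ }B],\qquad
R\pi_*L_0=[A\xrightarrow{\ \partial_0\ }B_0],\qquad
0\to J\to B\to B_0\to0,
\end{equation}
where $\partial$ lifts $\partial_0$. All of this commutes with base change. By Riemann--Roch, $\rk B=\rk A+N$, which is the dimension of the total space of $A$.

\subsection{Euler numbers}

On $M^\circ$ the map $\partial$ is injective on fibres, because $\deg L<0$. Its cokernel defines a section over $M^\circ$ of the Grassmannian of rank $N$ quotients of $B$.

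\begin{definition}\label{def:E}
Let $\rho\colon\widetilde M\to M$ be the closure of this section, and let $\mathbb V$ be the tautological quotient bundle on $\widetilde M$. We set
\[
\sE_{g,n}(r;k)=|r|^{1-2g}\int_{\widetilde M}c_N(\mathbb V).
\]
\end{definition}

The bundle $\mathbb V$ is $\rho^*R^1\pi_*L$ modulo torsion. Any proper birational model on which this quotient is locally free gives the same number, by the projection formula.

Let $Z_0\subset B$ be the closure of $\partial(A|_{M^\circ})$. The kernel of $\rho^*B\to\mathbb V$ maps properly and birationally onto $Z_0$. Hence
\begin{equation}\label{eq:main}
\int_{\widetilde M}c_N(\mathbb V)=\deg 0_B^![Z_0],
\end{equation}
where $0^!_B$ denotes intersection with the zero section.

\subsection{The virtual class}\label{sec:virtual}

If $r\le-2$, then $L_0$ and $L$ have negative degree on every component of every fibre, so they have no sections. We put $[M]^{\vir}=c_{\mathrm{top}}(R^1\pi_*L_0)\cap[M]$. Its push-forward to $\Mb_{g,n}$ is the Theta class, up to normalisation.

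If $r\ge2$, we use the construction of Chang, Li and Li \cite{CLL15}. A point of $X_0=\partial_0^{-1}(0)\subset A$ is a spin curve with a section $u\in H^0(C,L_0)$. The power $u^{r-1}$ is a section of $\omega_C\otimes L_0^{-1}$, so Serre duality defines a cosection
\[
\sigma\colon B_0|_{X_0}\longrightarrow\mathcal O_{X_0},\qquad
\sigma_u(\nu)=\langle u^{r-1},[\nu]\rangle,
\]
where $[\nu]$ is the class of $\nu$ in $H^1(C,L_0)$. The cosection vanishes only where $u=0$, and the normal cone $C_{X_0/A}\subset B_0|_{X_0}$ is supported in its kernel. The class $[M]^{\vir}$ is the image of this cone under the localised Gysin map of Kiem and Li \cite{KL13}. It has codimension $N-|d|$, and by \cite{CLL15}
\begin{equation}\label{eq:W}
W^r_{g,n}(a_1,\dots,a_n)=(-1)^{N-|d|}\,r^{1-g}\,p_*[M]^{\vir},\qquad a_i=r\theta_i-1 .
\end{equation}

For both signs of $r$ we define
\[
\sI_{g,n}(r;k)=\int_{[M]^{\vir}}\prod_{i=1}^n(\theta_i)_{d_i}\,\psi_i^{d_i}.
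\]
For $r\le-2$, the sequence $0\to J\to R^1\pi_*L\to R^1\pi_*L_0\to0$ and \eqref{eq:J} show that $\sI_{g,n}=|r|^{2g-1}\sE_{g,n}$.

Suppose now that $r\ge2$, and let $X=\partial^{-1}(0)\subset X_0$. Composing with $B\to B_0$ gives a cosection of $B|_X$, again denoted by $\sigma$. We write points of $B|_X$ as $(x,u,\nu)$, with $x\in M$, $u\in H^0(C_x,L)$ and $\nu\in B_x$. Let $Z\subset\ker\sigma$ be an integral closed substack of dimension $\rk B$. The degree $\loc(Z)$ of its localised Gysin image is given as follows \cite[section~2]{KL13}.
\begin{itemize}
\item If $u=0$ on $Z$, then $Z\subset B$ and $\loc(Z)=\deg0^!_B[Z]$.

\item Otherwise, let $\P X\subset\P A$ be the projectivisation of $X$. On $\P X$ the cosection gives a surjection $B\to\mathcal O(r-1)$, whose kernel we call $B^\sigma$. The total space of $\mathcal O_{\P X}(-1)$ maps to $X$, isomorphically away from $u=0$. Take the strict transform of $Z$ over this total space and intersect it with the divisor $\P X$. This gives a cycle $Z^\dagger$ of dimension $\rk B^\sigma$ in $B^\sigma$, and
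\begin{equation}\label{eq:loc}
\loc(Z)=-(r-1)\deg0^!_{B^\sigma}Z^\dagger .
\end{equation}
Every point of $Z^\dagger$ is a limit of points $(x,[u],\nu)$ with $(x,u,\nu)\in Z$ and $u\ne0$.
\end{itemize}
We extend $\loc$ linearly to cycles.

\begin{lemma}\label{lem:descent}
For $r\ge2$ we have $\sI_{g,n}(r;k)=\loc([C_{X/A}])$.
\end{lemma}

\begin{proof}
Push out the extension in \eqref{eq:resolution} along multiplication by $t\in\C$ on $J$. This gives a family of maps $A\to B^{(t)}$ lifting $\partial_0$. It equals $\partial$ at $t=1$ and $(\partial_0,0)\colon A\to B_0\oplus J$ at $t=0$. All the zero loci lie in $X_0$ and inherit its cosection, with the same proper degeneracy locus $M$. By deformation invariance \cite[section~5]{KL13}, the degree of the localised class does not depend on $t$. At $t=0$ the class is $c_{\mathrm{top}}(J)\cap[M]^{\vir}$, and we conclude by \eqref{eq:J}.
\end{proof}

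\section{Witten's numbers are Euler numbers}

In this section we prove the following theorem. Together with \eqref{eq:W}, it gives theorem~\ref{thm:A}.

\begin{theorem}\label{thm:euler}
For every admissible $(r,k)$ we have $\sI_{g,n}(r;k)=|r|^{2g-1}\,\sE_{g,n}(r;k)$. The equality holds separately on each connected component of $M$.
\end{theorem}

The case $r\le-2$ was seen above, so we assume that $r\ge2$.

\subsection{Limits of torsion classes}

Let $(C,L)$ be a nodal spin curve, and let $v$ be a vertex of its dual graph. We write $C_v$ for the normalised coarse component, pointed by its markings and its branches of nodes. Let $(g_v,n_v)$ be its type, and put $b_v=2g_v-2+n_v>0$, so that $\sum_vb_v=b$. Let $L_v$ be the line bundle on $C_v$ obtained by pulling $L$ back to the normalised twisted component and pushing forward.

\begin{proposition}\label{prop:torsion}
Let $(\mathcal C,L)$ be a point of $M$ over $\C[[s]]$ with smooth generic fibre, and let $\nu\in H^1(\mathcal C,L)$ be a non-zero torsion class. There exist a vertex $v$ of the special fibre and an effective divisor $D$ on $C_v$, supported at the branches of nodes, such that
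\begin{enumerate}
\item $\deg L_v(D)<-b_v$, and
\item the image of $\nu$ in $H^1(C_v,L_v(D))$ is zero.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a sum $H$ of sections through the smooth locus with $H^1(\mathcal C,L(H))=0$. Represent $\nu$ by a principal part $\tilde\nu\in H^0(L(H)|_H)$. Since $\nu$ is torsion, there is a section $a$ of $L(H)$ on the generic fibre with principal part $\tilde\nu$. Let $o_v\in\Z$ be the order of $a$ along the component $v$. If all $o_v$ were non-negative, then $a$ would extend over the normal surface $\mathcal C$ and $\nu$ would vanish. So some $o_v$ is negative.

Let $a_v$ be the restriction of $s^{-o_v}a$ to the component $v$. It is a non-zero meromorphic section of $L$. If $h$ is a branch at $v$ of a node with stabiliser of order $\ell$, let $m_h\in\frac1\ell\Z$ be the orbifold order of $a_v$ at $h$. Define
\[
m'_h=\begin{cases}
m_h&\text{if }o_v<0,\\
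\min(m_h,0)&\text{if }o_v=0,\\
0&\text{if }o_v>0.
\end{cases}
\]
We claim that the two branches $h$, $\bar h$ of any node satisfy
\begin{equation}\label{eq:concave}
m'_h+m'_{\bar h}\ge0 .
\end{equation}
Let $v$, $\bar v$ be the vertices of the two branches. Take an orbifold chart $xy=s^{\tau_0}$ in which $x$ is the coordinate on $h$, trivialise $L$, and expand $a=\sum_{j\in\Z}c_j(s)x^j$. The function
\[
\varphi(\tau)=\min_j\bigl(\operatorname{ord}_sc_j+j\tau\bigr),\qquad 0\le\tau\le\tau_0,
\]
is concave. At $0$ it has value $o_v$ and slope $\ell m_h$. At $\tau_0$ it has value $o_{\bar v}$ and slope $-\ell m_{\bar h}$. The function $\min(\varphi,0)$ is also concave, and its slopes at the two ends are $\ell m'_h$ and $-\ell m'_{\bar h}$. This proves \eqref{eq:concave}.

Let $\deg_vL$ be the orbifold degree of $L$ on the component $v$, and put $e_v=\deg_vL-\sum_{h\in v}m'_h$. By \eqref{eq:concave},
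\[
\sum_v(e_v+b_v)\le\deg L+b=0 .
\]
If $o_v<0$, then the principal part $s^{-o_v}\tilde\nu$ vanishes at $s=0$. So $a_v$ has no poles away from the nodes, which gives $e_v\ge0$ and $e_v+b_v>0$. At least one such vertex exists. There must therefore be another vertex $v$ with $e_v+b_v<0$, and it has $o_v\ge0$.

At this vertex all the $m'_h$ are non-positive. The sections of $L$ with order at least $m'_h$ at each branch $h$ thus form a line bundle $L_v(D)$ on $C_v$, with $D$ effective. Its degree is at most $e_v$, which proves (1). The restriction of $a$ to $C_v$, which is zero if $o_v>0$, is a section of $L_v(D+H)$ with principal part $\tilde\nu|_{C_v}$. This proves (2).
\end{proof}

\subsection{A vanishing criterion}

Condition (1) says that $h^1(C_v,L_v(D))$ exceeds the number $3g_v-3+n_v$ of moduli of $C_v$. We exploit this through the following lemma.

\begin{lemma}\label{lem:thom}
Let $\phi\colon S\to S'$ be a morphism of proper Deligne--Mumford stacks. Let $F$ and $F'$ be vector bundles on $S$ and $S'$, and let $f\colon F\to\phi^*F'$ be a continuous surjective map of complex vector bundles. Let $Z\subset F$ be an integral closed substack of dimension $\rk F$. If $f$ maps $Z$ into a closed substack $K\subset F'$ with $\dim K<\rk F'$, then $\deg0^!_F[Z]=0$.
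\end{lemma}

\begin{proof}
The degree is the pairing of the Thom class of $F$ with the Borel--Moore class of $Z$. Choose a continuous splitting $F\cong\ker f\oplus\phi^*F'$. The Thom class of $F$ is then the cup product of the pull-backs of the Thom classes of $\ker f$ and $F'$. On $Z$, the second factor is pulled back from
\[
H^{2\rk F'}(K,K\setminus S'),
\]
where $S'$ is the zero section. Rational cohomology can be computed on coarse spaces, and the coarse spaces of $K$ and $K\setminus S'$ have real dimension at most $2\rk F'-2$. So this group vanishes.
\end{proof}

\subsection{The components of the cone}

\begin{proof}[Proof of theorem~\ref{thm:euler}]
The cone $C_{X/A}\subset B|_X$ has pure dimension $\rk B$. Over $M^\circ$, the stack $X$ is the zero section and the cone is $\partial(A)$. Hence $[C_{X/A}]$ is the sum of $[Z_0]$ and of multiples of components lying over the boundary. By lemma~\ref{lem:descent} and \eqref{eq:main}, it suffices to prove that $\loc(Z)=0$ for each such component $Z$.

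\emph{Step 1: passing to a boundary stratum.} Let $\Gamma$ be the dual graph of the curve at the generic point of $Z$. Consider the fibre product of $p\colon M\to\Mb_{g,n}$ with the gluing map of $\Gamma$, with its reduced structure. It is finite over $M$. Replace $Z$ by an irreducible component of its pull-back that surjects onto it, and let $S$ be the connected component of the fibre product over which this lies. The formulae defining $\loc$ make sense over $S$, and the replacement multiplies $\loc(Z)$ by a positive number.

For each vertex $v$ of $\Gamma$, the family $(C_v,L_v)$ defines a morphism $\phi_v\colon S\to M_v$ to a stack of spin curves of type $(g_v,n_v)$. Over special points of $S$ the curve $C_v$ acquires further nodes. Choose a two-term resolution $R\pi_*L_v=[A_v\xrightarrow{\partial_v}B_v]$ on $M_v$.

\emph{Step 2: choice of a vertex.} For fixed $x$, the pairs $(u,\nu)$ with $[\nu]=0$ in $H^1(C_x,L)$ form the space $\ker\partial_x\times\operatorname{im}\partial_x$, of dimension $\rk A$. Since $\dim S<N$ and $\dim Z=N+\rk A$, there is a dense open $Z^\circ\subset Z$ on which $[\nu]\neq0$ and the dual graph is exactly $\Gamma$.

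The normal cone is the limit as $t\to0$ of the graphs of $t^{-1}\partial$ \cite[remark~5.1.1]{Ful98}, and $A|_{M^\circ}$ is dense in $A$. So every closed point of $Z^\circ$ is the value at $s=0$ of an arc $(x(s),u(s),\nu(s))$ in $A\oplus B$ whose generic curve is smooth and which satisfies
\[
t(s)\,\nu(s)=\partial u(s)
\]
for some non-zero $t(s)\in\C[[s]]$. The class of $\nu(s)$ in $H^1(\mathcal C,L)$ is torsion, and it is non-zero because its reduction is non-zero. Proposition~\ref{prop:torsion} thus provides a pair $(v,D)$ for each closed point of $Z^\circ$.

There are countably many pairs satisfying condition (1) of the proposition. For each of them $L_v(D)$ has negative degree, so the spaces $H^1(C_v,L_v(D))$ form a vector bundle on $M_v^\circ$, and condition (2) is Zariski closed on $Z^\circ$. As $Z^\circ$ is irreducible, a single pair $(v,D)$ works at all of its points. We fix this pair. Since $\deg L_v<0$, we also have
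\begin{equation}\label{eq:uzero}
u|_{C_v}=0\quad\text{on }Z^\circ .
\end{equation}

\emph{Step 3: a small substack of $B_v$.} Let $K\subset B_v$ be the closure of the kernel of the surjection $B_v\to R^1\pi_*L_v(D)$ over $M_v^\circ$. By condition (1),
\[
\dim K=\dim M_v+\rk B_v-h^1(C_v,L_v(D))<\rk B_v .
\]
The kernel is invariant under translation by $\partial_v(A_v)$, and hence so is $K$.

The restriction map $H^1(C,L)\to H^1(C_v,L_v)$ is surjective at every point of $S$. Locally on $S$ it lifts to a bundle map $B\to\phi_v^*B_v$, and a partition of unity gives a continuous global lift $f_0$. The map
\[
f=f_0+\partial_v\colon B\oplus\phi_v^*A_v\longrightarrow\phi_v^*B_v
\]
is then surjective. By condition (2) it sends $Z^\circ\times_S\phi_v^*A_v$ into $K$. By continuity the same holds with $Z$ in place of $Z^\circ$.

\emph{Step 4: conclusion.} Adding the summand $\phi_v^*A_v$ both to a bundle and to a cycle in it does not change the intersection with the zero section. If $u=0$ on $Z$, lemma~\ref{lem:thom} therefore gives $\loc(Z)=0$.

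Otherwise we use \eqref{eq:loc}. Let $T\subset\P X\times_MS$ be the closed locus where $u|_{C_v}=0$. By \eqref{eq:uzero}, the cycle $Z^\dagger$ lies over $T$. By continuity, $f$ sends $Z^\dagger\times_S\phi_v^*A_v$ into $K$. To apply lemma~\ref{lem:thom} to its components, we need $f$ to remain surjective on $B^\sigma\oplus\phi_v^*A_v$ over $T$. This amounts to
\[
u^{r-1}\notin H^1(C_v,L_v)^\vee\quad\text{inside}\quad H^1(C,L)^\vee=H^0(C,\omega_C\otimes L^{-1}).
\]
The elements of $H^1(C_v,L_v)^\vee$ vanish on all components outside $C_v$. At a point of $T$, the section $u$ is non-zero and vanishes on $C_v$, so $u^{r-1}$ is non-zero on one of those components. Hence $\loc(Z)=0$ in this case too.

The whole argument applies to each connected component of $M$ separately.
\end{proof}

\begin{example}
Take $r=2$, $(g,n)=(1,2)$ and $k=(5,1)$, and consider the component of odd spin structures. There the virtual class is $-1$, so the virtual integrand is $-\frac34\psi_1^2$. The sheaves $\pi_*L_0$ and $R^1\pi_*L_0$ are line bundles with first Chern classes $\frac12\lambda_1$ and $-\frac12\lambda_1$. The map $\pi_*L_0\to J$ vanishes on the divisor of elliptic tails, and its saturation projects isomorphically onto $L_0|_{p_1}$. So $\mathbb V$ has Chern roots $-\frac12\lambda_1$ and $\frac32\psi_1$. The theorem reduces to the identity $\int\psi_1^2=\int\lambda_1\psi_1=\frac1{24}$ on $\Mb_{1,2}$. The class $c_2(-R\pi_*L)=\frac34\psi_1^2-2\lambda_1\psi_1$ gives a different number, so the torsion does have to be removed.
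\end{example}

\section{Continuation to negative spin}\label{sec:continuation}

In this section we prove the following result.

\begin{theorem}\label{thm:poly}
For each chamber $\mathfrak c$ there is a polynomial $P_{\mathfrak c}$ of degree at most $4g-3+n$ with $\sE_{g,n}(r;k)=P_{\mathfrak c}(k/r)$ for all admissible $(r,k)$ such that $k/r\in\overline{\mathfrak c}$. It is determined by the values with either sign of $r$. The polynomials of two adjacent chambers agree on the hyperplane that separates them.
\end{theorem}

Throughout, $\eps=\pm1$ is the sign of $r$, and $x^{\underline m}=x(x-1)\cdots(x-m+1)$.

\subsection{The closed formula}

Let $\omega_{g,n}$ be the correlators of the Bouchard--Eynard topological recursion \cite{BE13} at the point $z=0$ of the spectral curve
\[
x=z^{|r|},\qquad y=z^{\eps},\qquad\omega_{0,2}=\frac{dz_1\,dz_2}{(z_1-z_2)^2},
\]
with the sign conventions of \cite{CCGG22}. Note that $x=y^r$. We use only the following two expressions for them.

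\begin{theorem}[{\cite{DNOPS19,CCGG22} for $r\ge2$; \cite{CGG22} for $r\le-2$}]\label{thm:TR}
Summing over all $k$ such that $(r,k)$ is admissible, we have
\[
\omega_{g,n}=\eps^n\sum_k\sI_{g,n}(r;k)\prod_{i=1}^nd\bigl(y_i^{-k_i}\bigr).
\]
\end{theorem}

\begin{theorem}[{\cite{ABDKS22,Hoc23,ABDKS24}; see also \cite{BCGS25} for $r\le-2$}]\label{thm:xy}
Define
\[
\Phi_n=\prod_{i=1}^n\frac{\exp\bigl(u_i(\cS(\hbar u_i\partial_{y_i})-1)\,y_i^r\bigr)}{\hbar u_i}\;
\sum_G\prod_{\{i,l\}\in E(G)}\frac{\hbar^2u_iu_l}{(y_i-y_l)^2-\hbar^2(u_i+u_l)^2/4},
\]
where $G$ runs over the connected simple graphs on $\{1,\dots,n\}$. Then
\[
\omega_{g,n}=(-1)^n\sum_{m_1,\dots,m_n\ge0}\ \prod_{i=1}^n\Bigl(-d_{y_i}\circ\frac1{dx_i}\Bigr)^{m_i}
\Bigl([\hbar^bu_1^{m_1}\cdots u_n^{m_n}]\,\Phi_n\;dy_1\cdots dy_n\Bigr).
\]
\end{theorem}

Multiply both expressions by $\prod_iy_i^{k_i}$ and integrate over a torus with $|z_1|>\dots>|z_n|$. Integrating by parts, and using $\partial_x^my^k=(k/r)^{\underline m}\,y^{k-rm}$, we obtain
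\begin{equation}\label{eq:coefficient}
\eps^n\,k_1\cdots k_n\,\sI_{g,n}(r;k)=[y_1^{-1}\cdots y_n^{-1}]
\sum_{m}\prod_{i=1}^n(k_i/r)^{\underline{m_i}}\,y_i^{k_i-rm_i}\;[\hbar^bu^m]\,\Phi_n ,
\end{equation}
where the Laurent expansion is taken on that torus.

\begin{remark}
We have rewritten the cited statements in our normalisation. As a check, for $(g,n)=(2,1)$ the right-hand side of \eqref{eq:coefficient} is
\[
\frac{r^{\underline4}\,q^{\underline4}}{1920}+\frac{(r^{\underline2})^2\,q^{\underline5}}{1152},\qquad q=3+\frac3r .
\]
At $r=2$ this is $\frac{105}{1024}$, which gives $\int_{\Mb_{2,1}}\psi_1^4=\frac1{1152}$. At $r=-2$ it is $-\frac9{1024}$, which gives $\int\Theta_{2,1}\psi_1=\frac3{128}$ for Norbury's class $\Theta_{g,n}=(-1)^n2^{g-1+n}p_*[M]^{\vir}$.
\end{remark}

\subsection{Flows and reciprocity}

Let $G$ be a connected simple graph on $\{1,\dots,n\}$ with edge set $E$. Orient each edge from its smaller to its larger end. For $f\in\Z^E$, let $(\dv f)_i$ be the outflow minus the inflow at $i$. It lies in the space $\{w\in\R^n:|w|=0\}$. A \emph{resonance chamber} is a connected component of the complement in this space of the hyperplanes $w_I=0$.

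\begin{lemma}\label{lem:flows}
Let $Q(f)$ be a polynomial divisible by every $f_e$, and let $\mathfrak d$ be a resonance chamber. There is a polynomial $Q_{\mathfrak d}$ of degree at most $\deg Q+|E|-n+1$ such that, for both signs $\eps$ and all integer points $w\in\eps\overline{\mathfrak d}$,
\[
\sum_{\dv f=w,\ \eps f>0}Q(f)=\eps^{|E|-n+1}\,Q_{\mathfrak d}(w).
\]
\end{lemma}

\begin{proof}
The facets of the cone $\dv(\R^E_{\ge0})$ lie in hyperplanes $w_I=0$. If $\mathfrak d$ is outside this cone, then all the sums are empty and we take $Q_{\mathfrak d}=0$. Suppose that $\mathfrak d$ is inside.

The orientation is acyclic and the incidence matrix is totally unimodular. Hence a sum of polynomial weights over $\{f\ge0,\ \dv f=w\}$ is polynomial in $w\in\overline{\mathfrak d}$, with the stated degree bound \cite{BV97}, \cite[section~4]{AB17}. By the divisibility of $Q$, we may restrict the sum to $f>0$. Applying this to $Q(f)$ and $Q(-f)$ gives polynomials $Q_{\mathfrak d}$ and $Q^-_{\mathfrak d}$.

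For an integer point $w\in\mathfrak d$, the set $\{f\ge0,\ \dv f=w\}$ is a lattice polytope of dimension $|E|-n+1$, with relative interior $\{f>0\}$. Ehrhart--Macdonald reciprocity with polynomial weights (see \cite[section~4]{AB17}) gives $Q_{\mathfrak d}(-w)=(-1)^{|E|-n+1}Q^-_{\mathfrak d}(w)$. This is then an identity of polynomials, and it is the claim for $\eps=-1$.
\end{proof}

\subsection{The chamber polynomials}

\begin{proof}[Proof of theorem~\ref{thm:poly}]
We expand \eqref{eq:coefficient}. At each vertex,
\[
\exp\bigl(u(\cS(\hbar u\partial_y)-1)y^r\bigr)=\sum_{0\le c\le h}\gamma_{h,c}(r)\,\hbar^{2h}u^{2h+c}y^{rc-2h},
\]
where $\gamma_{h,c}$ is a polynomial of degree at most $2h$ that is divisible by $r^c$. The factor of an edge $i<l$ is a sum of constant multiples of
\[
(\hbar u_i)^{s+1}(\hbar u_l)^{t+1}(y_i-y_l)^{-s-t-2},\qquad s,t\ge0,\quad s+t\text{ even}.
\]
On our torus $|y_i/y_l|^{\eps}>1$, so the binomial theorem gives
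\begin{equation}\label{eq:edge}
(y_i-y_l)^{-s-t-2}=\eps\sum_{\eps f>0}\binom{f+s}{s+t+1}\,y_i^{-f-s-1}\,y_l^{\,f-t-1}.
\end{equation}
The binomial coefficient is a polynomial in $f$ that vanishes for $-s\le f\le t$, and in particular at $f=0$.

A \emph{term} consists of a graph $G$, a pair $(h_i,c_i)$ at each vertex, and an integer $s_{e,i}\ge0$ at each end of each edge, playing the role of $s$ or $t$. Put
\[
j_i=2h_i-1+\sum_{e\ni i}(s_{e,i}+1).
\]
The power of $\hbar$ in the term is $|j|$, and the power of $u_i$ is $m_i=j_i+c_i$. There are finitely many terms with $|j|=b$, and they have $j_i\ge0$ for all $i$. The total exponent of $y_i$ in \eqref{eq:coefficient} is
\[
k_i-(r+1)j_i-(\dv f)_i-1 .
\]
The contributing flows are therefore those with $\eps f>0$ and
\[
\dv f=w:=k-(r+1)j=r\Bigl(q-\frac{|q|}{b}\,j\Bigr).
\]
By \eqref{eq:walls}, the vector $q-\frac{|q|}bj$ stays in one resonance chamber $\mathfrak d$ as $q$ varies in $\mathfrak c$. So $w\in\eps\overline{\mathfrak d}$ whenever $k/r\in\overline{\mathfrak c}$.

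Let $Q$ be the product of the binomial coefficients in \eqref{eq:edge} over all edges. By lemma~\ref{lem:flows}, the right-hand side of \eqref{eq:coefficient} is $\eps^{n-1}R_{\mathfrak c}(k)$, where
\begin{equation}\label{eq:R}
R_{\mathfrak c}(k)=\sum_{\text{terms}}\text{const}\cdot
Q_{\mathfrak d}\bigl(k-(r+1)j\bigr)\prod_{i=1}^n\gamma_{h_i,c_i}(r)\,(k_i/r)^{\underline{m_i}} .
\end{equation}
This expression does not involve $\eps$. We regard it as a rational function of independent variables $k_1,\dots,k_n$, with $r=|k|/b-1$. Theorem~\ref{thm:euler} now gives
\begin{equation}\label{eq:ER}
\sE_{g,n}(r;k)=\frac{R_{\mathfrak c}(k)}{r^{2g-1}\,k_1\cdots k_n}
\end{equation}
for both signs of $r$.

We next bound the degree. Each factor $r^{j_i}\gamma_{h_i,c_i}(r)(k_i/r)^{\underline{m_i}}$ is a polynomial of degree at most $2h_i+j_i$. The degree of $Q_{\mathfrak d}$ is at most $\sum s_{e,i}+2|E|-n+1=b+1-2|h|$. Hence $r^bR_{\mathfrak c}$ is a polynomial in $k$ of degree at most $2b+1$.

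Each of its terms is divisible by each $k_i$. This is clear if $m_i\ge1$. If $m_i=0$, then $j_i=0$ and $i$ is a leaf of $G$. The flow on its edge is then $\pm k_i$, and the binomial coefficient of that edge, which vanishes at $k_i=0$, is a factor of $Q_{\mathfrak d}$. So \eqref{eq:ER} is a polynomial in $k$ of degree at most $2b+1-n=4g-3+n$, divided by $r^{4g-3+n}$. It is therefore a polynomial of at most that degree in $q=k/r$ and $1/r=|q|/b-1$. This defines $P_{\mathfrak c}$.

Finally, consider a chamber, or a common facet of two chambers, and fix $\eps$. The admissible $k$ with $k/r$ in this cone include all large points of the lattice $\{k\in\Z^n:|k|\in b\Z\}$ lying in $\eps$ times the cone, except those on finitely many hyperplanes $k_i=lr$. None of these hyperplanes passes through the origin. So the admissible $k$ are Zariski dense in the linear span of the cone. The map $k\mapsto k/r$ is a birational involution of this span, so the points $k/r$ are dense too. The last two assertions of the theorem follow.
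\end{proof}

\begin{example}\label{ex:low}
In genus one, \eqref{eq:ER} gives
\[
\sE_{1,1}=\tfrac1{24}(q_1-1)(2-q_1),\qquad
\sE_{1,2}=\tfrac1{24}(q_1-1)(q_2-1)(2-q_2)\quad\text{for }q_1\le q_2 .
\]
At $q=(\frac12,\frac52)$ we have $r=2$, and the value $\frac1{64}$ encodes $\int_{\Mb_{1,2}}\psi_2^2=\frac1{24}$. At $q=(\frac12,\frac12)$ we have $r=-2$, and the value $\frac1{64}$ encodes $\int\Theta_{1,2}=\frac18$.
\end{example}

\begin{remark}\label{rem:classes}
The classes $|r|^{1-2g}p_*[M]^{\vir}$ themselves do not continue from positive to negative $r$. Take $(g,n)=(1,2)$ and $\theta_1+\theta_2=1+2/r$, so that they have degree one, and restrict them to the divisor $\Mb_{1,1}\times\Mb_{0,3}$. For $r>0$ the gluing property gives degree zero, because $W^r_{1,1}$ and $W^r_{0,3}$ are constants. For $r<0$ the bundle $R^1\pi_*L_0$ comes from the elliptic component, and the degree is $\sE_{1,1}=\frac{r-1}{24r^2}\neq0$.
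\end{remark}

\section{The value $r=-1$}

\subsection{Amplitudes of the $c=1$ string}

Let $n\ge2$. No hyperplane \eqref{eq:walls} meets the cone $\mathfrak c_0=\{q_1+\dots+q_{n-1}<|q|/b\}\subset\R^n_{>0}$, so this cone is a chamber.

\begin{proposition}\label{prop:amplitude}
With $\kappa=k_1+\dots+k_{n-1}$, we have
\[
P_{\mathfrak c_0}(-k_1,\dots,-k_{n-1},\kappa)=(\kappa-1)^{\underline{b-1}}\;[z^{2g}]\,
\frac{\cS(k_1z)\cdots\cS(k_{n-1}z)}{\cS(z)^{\kappa+2}} .
\]
\end{proposition}

\begin{proof}
Let $I=\{1,\dots,n-1\}$. Every edge at the vertex $n$ is incoming, so a term of \eqref{eq:R} vanishes unless $q_I>j_I|q|/b$ on $\mathfrak c_0$. This forces $j_I=0$. Then $G$ is the star centred at $n$, each leaf has $h_i=s_{e,i}=0$, and the flow from the leaf $i$ is $k_i$. Write $y=y_n$, $u=u_n$ and $y_\pm=y\pm\hbar u/2$. Summing over the remaining index of each edge gives
\[
R_{\mathfrak c_0}(k)=[y^{-1}]\sum_{m\ge0}(k_n/r)^{\underline m}\,y^{k_n-rm}\,[\hbar^bu^m]\,
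\frac{e^{u(\cS(\hbar u\partial_y)-1)y^r}}{\hbar u}\prod_{i<n}\bigl(y_+^{k_i}-y_-^{k_i}\bigr).
\]

Both sides of the proposition are polynomials, so we may assume that $k_1,\dots,k_{n-1}$ are positive integers with $\kappa\ge b$. Put $k_n=-\kappa$, so that $r=-1$. For a power series $F(u)$ we have $\sum_m\kappa^{\underline m}y^{m-\kappa}[u^m]F=\kappa!\,[u^\kappa]\,e^{u/y}F$. Moreover $u\,\cS(\hbar u\partial_y)\,y^{-1}=\mu\log(y_+/y_-)$, where $\mu=1/\hbar$. Hence
\[
R_{\mathfrak c_0}(k)=\kappa!\,[\hbar^bu^\kappa y^{-1}]\,\frac1{\hbar u}\Bigl(\frac{y_+}{y_-}\Bigr)^{\mu}\prod_{i<n}\bigl(y_+^{k_i}-y_-^{k_i}\bigr).
\]
The coefficient of $y^{-1}$ is unchanged by the shift $y\mapsto y+\hbar u/2$. After this shift we put $t=\hbar u/y$ and find
\begin{equation}\label{eq:amplitude}
R_{\mathfrak c_0}(k)=[\mu^{\kappa-b}]\,\mathsf A,\qquad
\mathsf A=\kappa!\,[t^{\kappa+1}]\,(1+t)^\mu\prod_{i<n}\bigl((1+t)^{k_i}-1\bigr).
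\end{equation}
The substitution $1+t=e^z$ gives
\[
\mathsf A=\kappa!\,k_1\cdots k_{n-1}\Res_{z=0}\ e^{\mu z}z^{n-\kappa-3}\,
\frac{\prod_{i<n}\cS(k_iz)}{\cS(z)^{\kappa+2}}\,dz .
\]
By \eqref{eq:ER}, it remains to extract the coefficient of $\mu^{\kappa-b}$ and divide by $\kappa\,k_1\cdots k_{n-1}$. This gives the stated formula.
\end{proof}

\begin{remark}
The polynomial $\mathsf A$ in \eqref{eq:amplitude} is the all-genus tachyon amplitude with one negative momentum given by the Ward identities of \cite{DMP93}, up to the normalisation of the tachyons and the rotation $\mu\mapsto\mathrm i\mu$. For example, $(g,n)=(1,3)$ gives $\frac1{24}(\kappa-1)(\kappa-2)(k_1^2+k_2^2-\kappa-2)$, in agreement with \cite[equation~(2.27)]{Muk03}.
\end{remark}

\subsection{The Euler characteristic}

\begin{proposition}\label{prop:chi}
For every chamber $\mathfrak c$ we have $P_{\mathfrak c}(0)=\chi(\mathcal M_{g,n})$.
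\end{proposition}

\begin{proof}
All the hyperplanes \eqref{eq:walls} contain the origin. By theorem~\ref{thm:poly}, the value $P_{\mathfrak c}(0)$ is therefore independent of the chamber. For $n\ge2$, proposition~\ref{prop:amplitude} gives
\[
P_{\mathfrak c_0}(0)=(-1)^{b-1}(b-1)!\,[z^{2g}]\,\cS(z)^{-2}
=(-1)^n\,\frac{(2g-3+n)!\,(2g-1)}{(2g)!}\,\mathrm B_{2g},
\]
where $\mathrm B_{2g}$ is the Bernoulli number. This is $\chi(\mathcal M_{g,n})$ by the Harer--Zagier formula \cite{HZ86}.

For $n=1$, theorem~\ref{thm:A} and the dilaton equation give
\[
\sE_{g,2}(r;k_1,r+1)=\frac{2g-1}r\,\sE_{g,1}(r;k_1),\qquad k_1=(r+1)(2g-1),
\]
for all large $r$. The vectors $(k_1,r+1)$ lie on one ray, so both sides are polynomials in $1/r$. At $r=-1$ the identity shows that the constant term for $n=1$ is $\chi(\mathcal M_{g,2})/(1-2g)=\chi(\mathcal M_{g,1})$.
\end{proof}

\end{document}
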